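\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\co}{\mathbb{C}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\hp}{\mathbb{H}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[Renormalization with real critical exponents]{Renormalization of multimodal maps with real critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exponential convergence of renormalization for multimodal maps with the same bounded combinatorics, for all real critical exponents $\ell_i\geq 10^4$. We also show that convergence can fail when exponents close to $1$ are allowed.
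\end{abstract}

\maketitle

\section{Introduction}

Universality is observed for critical points of the form $|x|^\ell$ with any real $\ell>1$, but its proofs need the map to be a holomorphic branched covering. For quadratic unimodal maps they are due to Sullivan \cite{Su}, McMullen \cite{Mc} and Lyubich \cite{Ly}. Smania \cite{Sm2} proved exponential convergence of renormalization for compositions of quadratic unimodal maps with bounded combinatorics, and later hyperbolicity \cite{Sm3}. Other even exponents and unbounded combinatorics are treated by Avila and Lyubich \cite{AL}, Clark and Trejo \cite{CT} and Wang \cite{Wa}.

Much less is known when the exponent is not an even integer. Martens \cite{Ma} constructed periodic points of unimodal renormalization for all $\ell>1$. The convergence results that we know are perturbative. Collet, Eckmann and Lanford \cite{CEL} treat period doubling for $\ell$ near $1$. Cruz and Smania \cite{CS} and Gorbovickis and Yampolsky \cite{GY} treat unimodal maps with $\ell$ in a neighborhood of an even integer, whose size depends on the combinatorial bound. On the related problem of monotonicity in the family $|x|^\ell+c$, see Levin, Shen and van Strien \cite{LSS}, for large $\ell$ and restricted combinatorics, and the preprint \cite{BR}.

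We prove that \emph{renormalization converges exponentially, and the postcritical set is $C^{1+\beta}$ rigid, for any number of critical points, any bounded combinatorics and any real exponents $\ell_i\geq10^4$} (Theorem \ref{main}). The threshold does not depend on the combinatorics. To our knowledge this is new even for unimodal period doubling.

One would like to have the same statement for all exponents $\ell_i>1$. We show that \emph{this is false}: with one exponent equal to $4$ and the others close to $1$, there are two different periodic points of renormalization with the same combinatorics (Theorem \ref{counter}). We do not determine the optimal range of exponents, and we do not treat unbounded combinatorics. The example has many critical points, so it does not decide the unimodal problem for small $\ell$.

\subsection{Outline of paper}

We use a real version of Thurston's pullback \cite{DH2}. The difficulty is that a quasiconformal map cannot be lifted by $z^\ell$. In section \ref{masses} we lift infinitesimal deformations, and we measure them against weights which satisfy a Harnack inequality. The main estimate says that the lift does not expand them. Section \ref{ren} contains the a priori bounds. In section \ref{pull} we join two maps by three families of pullback operators. The gluing used there is modelled on the external classes of Douady and Hubbard \cite{DH1} and on Sullivan's pullback argument. In section \ref{conv} we show that these deformations have an exponentially small effect on deep levels, and we prove Theorem \ref{main}. Section \ref{small}, which is independent of the others, contains the counterexample. The real bounds are recalled in the appendix.

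\subsection{Multimodal maps}

We follow the terminology of \cite{Sm2}. Let $I=[-1,1]$.

\begin{defi}
A \textbf{multimodal map of type $n$ with exponents $\ell_1,\dots,\ell_n>1$} is a composition $f=f_n\circ\dots\circ f_1$, given with its factors, of maps
$$f_i=\phi_i\circ Q_i\colon I\to I,\qquad Q_i(x)=-|x|^{\ell_i}.$$
Here $\phi_i$ is real analytic on $[-1,0]$, $\phi_i'>0$, $\phi_i(-1)=-1$ and $\phi_i(0)\geq0$. The \textbf{extended map} is $F(x,i)=(f_i(x),i+1 \bmod n)$. We call $\re\times\{i\}$ the $i$-th line.
\end{defi}

A \textbf{restrictive cycle} is a family of $q>n$ closed intervals with disjoint interiors, which $F$ maps cyclically one into the next, boundary into boundary. We require that each critical point is the center of one of them, called \textbf{central}, and that the others are mapped diffeomorphically onto their successors. Take $q$ minimal and the intervals maximal. Rescale each central interval to $I$, with its periodic endpoint at $-1$. The transitions between successive central intervals are then the factors of a map $Rf$ of type $n$, the \textbf{renormalization} of $f$. Its exponents are a permutation of those of $f$.

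If $f$ is infinitely renormalizable, $R^kf$ corresponds to a cycle of $q_k$ \textbf{intervals of level $k$}. The combinatorics is \textbf{bounded by $N$} if $q_{k+1}\leq Nq_k$ for all $k$. Two maps have the \textbf{same combinatorics} if their intervals of each level are ordered and permuted in the same way, with the central ones corresponding. This depends only on the itineraries of the critical points. We denote by $P$ the closure of the union of the critical orbits of $F$.

\section{Vector fields and masses}\label{masses}

\subsection{Beltrami fields}

Let $\hp$ be the upper half plane with its hyperbolic metric, and write $|\nabla u|_{\hp}=\Imag z\,|\nabla u|$. For a Beltrami field $\mu$ on $\hp$, let $\norm{\mu}$ be the supremum of its quadratic means over hyperbolic balls of radius one. We extend fields to $\co$ by symmetry, so they can also be pulled back by anticonformal maps.

If $\norm\mu<\infty$, the mean value inequality gives $\int_\hp|\mu q|\leq C\norm\mu\int_\hp|q|$ for holomorphic $q$. Hence the usual infinitesimal theory \cite{GL} applies to such fields. The Cauchy integral gives a symmetric solution $V\in W^{1,2}_{loc}(\co)$ of $\db V=\mu$. Among solutions of mean growth $o(|z|^2)$, it is unique up to a real affine function. We say that $\mu$ \textbf{represents} the trace $v$ of $V$ on $\re$. If $v(0)=v(1)=0$, then
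\begin{equation}\label{cauchy}
v(a)=-\frac2\pi\Real\int_\hp\mu\,q_a\,dA,\qquad q_a(z)=\frac{a(a-1)}{z(z-1)(z-a)}.
\end{equation}
With this normalization, the quadratic means of $V$ and $|\nabla V|_\hp$ on the unit ball about $z$ are at most $C\norm\mu|z|(1+|\log|z||)$. The Zygmund norm of $v$ is at most $C\norm\mu$. The field $\mu$ represents $0$ exactly when it annihilates all integrable holomorphic $q$.

We consider increasing homeomorphisms of $\re$ up to postcomposition with increasing affine maps. The \textbf{velocity} of a path $h_s$, $0\le s\le1$, is $\dot h_s\circ h_s^{-1}$. If it is represented by fields of norm at most $Z$, then $h_s\circ h_0^{-1}$ extends to a flow of $e^{CZ}$-quasiconformal maps. This follows from the Beurling--Ahlfors extension and \cite{Re}.

\begin{defi}
A \textbf{mass} is a finite measure $m$ on $\hp$ whose density $\rho_m$ with respect to hyperbolic area is positive and satisfies
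$$|\nabla\rho_m|_\hp\leq(5+\sin^2\arg z)\,\rho_m .$$
It is \textbf{tame} if $|\nabla\rho_m|_\hp\leq5\rho_m$.
\end{defi}

Both classes are closed under sums. The density of a mass varies by a bounded factor on a set of bounded hyperbolic diameter; we call this the Harnack inequality. Differentiation shows that $|q_a|\,dA$ and $|z-\overline{z_0}|^{-4}dA$, for $z_0\in\hp$, are tame. Therefore
\begin{equation}\label{equiv}
C^{-1}\norm\mu^2\leq\sup_m\frac1{m(\hp)}\int|\mu|^2dm\leq C\norm\mu^2 .
\end{equation}

\begin{lem}\label{pick}
Let $G\colon\hp\to\hp$ be a conformal or anticonformal embedding, with hyperbolic derivative of norm $\kappa\leq1$. Then
$$|\nabla\log\rho_{G^*m}|_\hp\leq\kappa\,|\nabla\log\rho_m|_\hp\circ G+4(1-\kappa).$$
In particular the pullback of a tame mass is tame.
\end{lem}

\begin{proof}
We have $\rho_{G^*m}=\kappa^2\rho_m\circ G$. Pick's inequality says that $|a_2|\leq2|a_1|(1-|a_1|)$ for a univalent self-map $a_1z+a_2z^2+\cdots$ of the disc. In invariant form it reads $|\nabla\log\kappa|_\hp\leq2(1-\kappa)$.
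\end{proof}

\subsection{Lifting by a power map}

Let $Q(x)=-|x|^\ell$. The lift of a homeomorphism $h$ of $\re$ is
$$Q^*h(x)=\sgn(x)\,|h(Q(x))-h(0)|^{1/\ell}.$$
If $h(0)=0$, the lift transforms a velocity $v$ into $v^\sharp=(v\circ Q-v(0))/Q'$. The \textbf{side sectors} are the two sectors in $\hp$ with vertex $0$ and angle $\pi/\ell$ which are adjacent to $\re$. On each of them $Q$ extends to a conformal or anticonformal map onto $\hp$.

\begin{pro}[Lifts do not expand]\label{fold}
Let $\ell\geq10^4$. There are a real linear operator $\mu\mapsto\mu^\sharp$ and a Markov kernel $m\mapsto m_\sharp=m_c+m_r$, the sum of two positive kernels, with the following properties. Here $m$ is any mass.
\begin{enumerate}
\item If $\mu$ represents $v$, then $\mu^\sharp$ represents $v^\sharp$. On the side sectors $\mu^\sharp$ is the pullback of $\mu$ by $Q$. For $\pi/4\leq\arg z\leq3\pi/4$, the number $\mu^\sharp(z)\overline z/z$ is real.
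\item The kernel sends $z$ into the half circle $|w|=|z|^\ell$. On the side sectors it is the map $Q$, and it contributes only to $m_c$. Moreover
$$\rho_{m_r}(w)\geq c(\ell)\sin^2(\arg w)\,\rho_m(i|w|^{1/\ell}).$$
\item If $0\leq\beta\leq1/4$ and $|\nabla\beta|_\hp\leq1/4$, then $m_\sharp-\beta m_r$ is tame.
\item We have
$$\int|\mu^\sharp|^2dm\leq\int|\mu|^2dm_\sharp-\frac12\int\big(\Imag(\mu\,\overline w/w)\big)^2dm_r .$$
\end{enumerate}
\end{pro}

\begin{proof}
After the reflection $w\mapsto-\overline w$ we may take $Q(x)=|x|^\ell$. We use the coordinate $\zeta=x+iy$, with $w=e^\zeta$ in the target and $z=e^{\zeta/\ell}$ in the source. The two half planes become strips of widths $\pi$ and $\ell\pi$. Put $y_0=2000\pi$. Let $\chi(y)$ be $1$ for $y\leq y_0$, be $0$ for $y\geq y_0+2\pi$, and be affine in between. Note that $y_0+2\pi\le\ell\pi/4$ and $2y_0\leq\ell\pi/2$.

\textbf{The field.} Normalize $v(0)=0$ and let $u=V(w)/w=a+ib$. It is real on $y=0$ and on $y=\pi$, so it extends by reflection to a $2\pi i$-periodic function, with $b$ odd in $y$. Its mean over a period is a real function $A(x)$. Put
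$$\nu=(\partial_x+i\partial_y)u=2\mu\,\overline w/w,\qquad \nu^\circ=\nu-A',\qquad B=\int_{y_0}^yb\,dy .$$
Then $\nu^\circ$ has mean zero in $y$, and $B$ vanishes at $y_0$ and at $y_0+2\pi$. For $0\leq y\leq\ell\pi/2$ define
$$u^\sharp=A+\chi(u-A)-i\chi'B,$$
and extend it by reflection in the line $y=\ell\pi/2$, where it is real. The field $V^\sharp=zu^\sharp/\ell$ is in $W^{1,2}_{loc}$, has mean growth $o(|z|^2)$, and has trace $v^\sharp$. Let $\mu^\sharp=\db V^\sharp$. In the lower half of the strip,
\begin{equation}\label{nu}
\nu^\sharp:=2\mu^\sharp\,\overline z/z=A'+\chi\nu^\circ+i\chi'e,\qquad e=a-A-B_x .
\end{equation}
The purpose of $B$ is to make the last term purely imaginary. This proves (1).

\textbf{The mass.} Reflect the upper half of the wide strip onto the lower half, and let $m(x,y)$ be the Euclidean density of the resulting measure. With probability $\chi(y)$, send $(x,y)$ to its image in the narrow strip under the reflections in the lines $y\in\pi\mathbb Z$. This defines $m_c$. With probability $1-\chi(y)$, spread it uniformly over $\{x\}\times(0,\pi)$. This defines
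$$m_r=\frac{M(x)}\pi\,dx\,dy,\qquad M(x)=\int_0^{\ell\pi/2}(1-\chi)\,m\,dy .$$
Statement (2) follows from the Harnack inequality.

The hyperbolic metric of the wide strip is $|d\zeta|/\lambda$, where $\lambda=\ell\sin(y/\ell)\geq2y/\pi$. Thus $|\nabla\log m|\leq8/\lambda\leq1/500$ for $y\geq y_0$. With $p(x)=m(x,y_0)$ we get
\begin{equation}\label{weights}
m\leq1.02\,p\ \text{ where }\chi'\neq0,\qquad M\geq490\,p,\qquad \frac{|p'|}p,\ \frac{|M'|}M\leq\frac1{500}.
\end{equation}

Each strip $j\pi<y<(j+1)\pi$ is an embedded copy of the narrow strip, with $\kappa=|\sin y|/\lambda$. We have $\kappa\,(1+\sin^2(y/\ell))\leq1$. For $y\geq\pi$ this holds because $\kappa\leq1/3$, and for $y<\pi$ it follows from $\sin y\leq y(1-y^2/\pi^2)$. By Lemma \ref{pick}, each copy gives a tame mass before we multiply it by $\chi$. The derivative of $\chi$, which affects two copies, adds at most $p\sin^2y$ to the hyperbolic gradient. By (\ref{weights}) this is at most $0.01\rho_{m_r}$, since $\rho_{m_r}=M\sin^2y/\pi$. Also $|\nabla((1-\beta)\rho_{m_r})|_\hp\leq2.3\rho_{m_r}$. As $2.31<5(1-\beta)$, we obtain (3).

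\textbf{The inequality.} Write $\langle\cdot\rangle$ for the mean over a period in $y$, and put $\norm g_p^2=\int\langle|g|^2\rangle\,p\,dx$. For $j\neq0$, the Fourier coefficients in $y$ satisfy $u_j'-ju_j=\nu_j$. Since $u_j$ grows at most linearly in mean, it is, up to sign, the convolution of $\nu_j$ with the restriction of $\exp(-|jx|)$ to a half line. By (\ref{weights}),
$$\norm{u_j}_p\leq2\norm{\nu_j}_p/|j|,\qquad \norm{u_j'}_p\leq3\norm{\nu_j}_p .$$
Since $|B_x|\leq2\pi\langle b_x^2\rangle^{1/2}$, it follows that $\norm e_p\leq(2+6\pi)\norm{\nu^\circ}_p\leq21\norm{\nu^\circ}_p$.

By (\ref{nu}), the real part of $\nu^\sharp$ is a convex combination of $\Real\nu$ and $A'$. Hence
$$|\nu^\sharp|^2\leq\chi|\nu|^2+(1-\chi)A'^2+2|\chi'||\nu^\circ||e|+\chi'^2e^2 .$$
Integrate this against $m$, and use $A'^2=\langle|\nu|^2\rangle-\langle|\nu^\circ|^2\rangle$. The first two terms give $\int|\nu|^2dm_\sharp-\int|\nu^\circ|^2dm_r$. The last two give at most
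$$2\pi\cdot1.02\Big(\frac{21}\pi+\frac{21^2}{4\pi^2}\Big)\norm{\nu^\circ}_p^2\leq120\norm{\nu^\circ}_p^2\leq\frac12\int|\nu^\circ|^2dm_r .$$
Since $\Imag\nu^\circ=\Imag\nu$, this proves (4).
\end{proof}

\section{Renormalization}\label{ren}

Until the end of section \ref{conv}, the exponents are at least $10^4$, and all maps are infinitely renormalizable with combinatorics bounded by $N$. Unless we say otherwise, constants depend only on $N$ and on the list of exponents. This includes the constants implicit in $\asymp$ and in the words ``definite'' and ``well inside''.

\begin{pro}[Real bounds]\label{real}
For all large $k$ the following holds.
\begin{enumerate}
\item If $L'\subset L$ have levels $k+1$ and $k$, then $|L'|\asymp\dist(L',\partial L)\asymp|L|$.
\item The diffeomorphism from an interval of level $k$ onto the next central interval extends over a definite neighborhood of the latter. The total length of the corresponding pullbacks of this neighborhood tends to $0$ with $k$.
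\item The maps $\phi_i$ of $R^kf$ are holomorphic and uniformly bounded on a definite neighborhood of $[-1,0]$. All periodic points of a limit of such renormalizations are repelling.
\end{enumerate}
\end{pro}

These bounds are essentially known \cite{BL,Su,Sm1}; see the appendix. By (1), the total length of the intervals of level $k$ decreases exponentially, and $P\cap L$ is well inside $L$.

For an interval $L$ with endpoints $a<b$, let
$$D_\theta(L)=\Big\{z\colon\Big|\arg\frac{z-a}{b-z}\Big|<\theta\Big\}.$$
Thus $D_{\pi/2}(L)$ is a disc and $D_\pi(L)$ is a slit plane. We use a simple form of a lemma of de Faria and de Melo \cite{FM}.

\begin{lem}\label{angle}
Let $G$ be real and univalent near $L$. If $G$ extends to a holomorphic map $D_\pi(L)\to D_\pi(G(L))$, as a root does, then $G(D_\theta(L))\subset D_\theta(G(L))$. If $G$ is univalent on a neighborhood of fixed size and $L$ is small, then $G(D_\theta(L))\subset D_{\theta+C(\theta)|L|}(G(L))$.
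\end{lem}

\begin{proof}
The first statement is the Schwarz lemma. For the second, the divided differences of $G$ at $(a,z)$ and at $(z,b)$ have ratio $1+O(|L|)$.
\end{proof}

We will choose an angle $\theta$ close to $\pi$, and then replace $f$ by a deep renormalization. So we can assume that Proposition \ref{real} holds for all $k\geq0$. By Lemma \ref{angle}, we can also assume that $G_i=\phi_i^{-1}$ is univalent on $D_{(\theta+\pi)/2}(J^+)$. Here $J^+$ is a definite neighborhood of $I$ which does not depend on $\theta$.

The multiplier of $f$ at $-1$ is $\Lambda^n$, with $\Lambda-1\asymp1$. Choose small definite numbers $\delta_i$ with $\Lambda\delta_{i+1}=f_i'(-1)\delta_i$, and let $J_i=[-1-\delta_i,1+\delta_i]$. Then
\begin{equation}\label{escape}
Q_i(\partial J_i)\text{ lies to the left of }G_i(J_{i+1}),\text{ at a definite distance.}
\end{equation}
Also, $f_i$ maps $[-1+\delta_i,1-\delta_i]$ well inside the next interval of this kind. Apply this to each $R^kf$ and pull back. We obtain, well inside every interval $L$ of level $k$, an interval $L^-$ such that
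\begin{equation}\label{trap}
P\cap L\text{ is well inside }L^-,\qquad F(L^-)\text{ is well inside }L_1^-\text{ if $L$ is central},
\end{equation}
where $L_1$ is the successor of $L$. If $L$ is not central, then $F(L^-)=L_1^-$.

\section{Pullback operators}\label{pull}

\subsection{External structure}

We omit the index of the line when it is clear. Let $S\colon D_\pi(J)\to D_\theta(J)$ be the real conformal map which fixes $0$ and the endpoints of $J$. It tends to the identity as $\theta\to\pi$. The domain $\Omega=GS(\hp)$ is bounded by $G(J)$ and an analytic arc.

Fix a symmetric smooth function $\xi$ with compact support in $D_\pi(J)$. We take it equal to $1$ on a complex neighborhood $U$ of $I$, and such that $\db\xi$ vanishes to infinite order on $\re$. Put
$$E_s=\id+(1-s)\,\xi\cdot(S^{-1}-\id),\qquad E=E_0 .$$
Let $\epsilon$ be the supremum of $|S^{-1}-\id|$ on a fixed neighborhood of the support of $\xi$. It tends to $0$ as $\theta\to\pi$. The maps $E_s$ are diffeomorphisms, conformal on $U$ and equal to the identity on $\re\setminus J$. On $U$ we have $GSE=G$.

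Let $\omega$ be a Beltrami coefficient on $\hp\setminus\Omega$. Let $h$ be quasisymmetric, with a quasiconformal extension $H$. Let $\Phi$ be a quasiconformal map of $\hp$, fixing $\infty$, whose dilatation is $\omega$ outside $\Omega$ and is that of $H\circ(GS)^{-1}$ on $\Omega$. Define
$$W_\omega(h)=\Phi|_\re,\qquad G^h=\Phi\circ GS\circ H^{-1}.$$
The map $G^h\colon\hp\to\hp$ is univalent. We call $\hp\setminus G^h(\hp)$ the \textbf{gap}.

Up to a common affine map, $G^h$ and $\Phi|_{\hp\setminus\Omega}$ depend only on $h|_{\re\setminus J}$. Indeed, two choices differ by a homeomorphism of $\hp$ which is conformal off a quasiarc. In particular $W_\omega(h)$ does not depend on $H$.

Now let $\tilde f$ be a second map with the same exponents and combinatorics, prepared in the same way with the same $\theta$. On each line let $\eta$ be the homeomorphism which is the order preserving conjugacy on $P$, is a linear map $x\mapsto cx$ from $\re\setminus J$ onto $\re\setminus\tilde J$, and is affine on the remaining intervals. By Proposition \ref{real}(1) it is uniformly quasisymmetric.

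Choose a quasiconformal map $\Psi\colon\hp\setminus\Omega\to\hp\setminus\tilde\Omega$ such that
\begin{equation}\label{psi}
\Psi\circ GS=\tilde G\tilde S\circ\eta\ \text{ on }\re\setminus J_{i+1},\qquad \Psi\circ Q=Q\circ\eta\ \text{ on }\re\setminus J_i .
\end{equation}
These conditions say that $\Psi=\tilde G(c\,G^{-1})$ on the arc of $\partial\Omega$, and that $\Psi$ is linear on a ray. By (\ref{escape}) they extend to a bi-Lipschitz correspondence between the boundaries of two quasidiscs. So $\Psi$ exists, with dilatation bounded in terms of $\theta$. From now on $\omega$ is the Beltrami coefficient of $\Psi$.

Normalize homeomorphisms by $h(\pm1)=\pm1$. For $0\leq s\leq1$ define
$$\sigma_s(h)=Q^*W_0(E_s\circ h\circ E^{-1}),\qquad \tau_s(h)=Q^*W_{s\omega}(h\circ E^{-1}),$$
and let $\tilde\sigma_s$ be the first operator for $\tilde f$. These operators take a homeomorphism of the line $i+1$ to one of the line $i$. Their powers are taken cyclically, so that time $t$ corresponds to the line $-t\bmod n$.

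\begin{lem}\label{ends}
We have $\sigma_0(\id)=\id$ and $\sigma_1=\tau_0$. Moreover $\tau_1^t(\eta)=\tilde\sigma_1^t(\id)\circ\eta$ on $P$, up to an affine map.
\end{lem}

\begin{proof}
The first two statements are immediate. For the third we show by induction that $\tau_1^t(\eta)=\tilde\sigma_1^t(\id)\circ\eta^t$, where $\eta^t=\eta$ on $P$ and on $\re\setminus J$.

Extend $\Psi$ to $\Omega$ as $\tilde G\tilde S\circ H\circ(GS)^{-1}$, where $H$ is a quasiconformal extension of $\tilde E\circ\eta^t\circ E^{-1}$. By (\ref{psi}) we get a quasiconformal map $\Psi^t$ of $\hp$. It fixes $0$, because $\eta^t$ matches the critical values. Comparing dilatations, we see that for every $\tilde h$
$$W_\omega(\tilde h\circ\eta^t\circ E^{-1})=\tilde W_0(\tilde h\circ\tilde E^{-1})\circ\Psi^t .$$
So we can take $\eta^{t+1}=Q^*\Psi^t$. It equals $\eta$ outside $J$ by (\ref{psi}). On $P$ it satisfies $\tilde f_i\circ\eta^{t+1}=\eta\circ f_i$ and preserves signs, so it equals $\eta$ there too.
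\end{proof}

Let $h^t$ be an orbit of $\sigma_s$ or $\tau_s$. Normalize $\Phi$ to fix $-1$ and $0$, and let $G^t$ be the univalent map that appears in the passage from $h^{t-1}$ to $h^t$. Then
\begin{equation}\label{conj}
Q\circ h^t=G^t\circ E_s\circ h^{t-1}\circ F\quad\text{on }I,
\end{equation}
where $E_s$ is omitted for $\tau_s$. Thus the $h^t$ conjugate $F$ to a sequence of maps, in which forward iteration decreases $t$.

\subsection{Transport of masses}

Let $h^t_s$ be $\sigma_s^t(\id)$ or $\tau_s^t(h_s^0)$. In the second case $h_s^0$ is the path from $\id$ to $\eta$ obtained by scaling the Beltrami coefficient of an extension of $\eta$. Fix $s$. We define fields $\mu^t$ which represent the velocities of $h^t_s$. We start from $\mu^0=0$ in the first case, and from a bounded field in the second. The passage from $\mu^{t-1}$ to $\mu^t$ has three steps. Taken in reverse order, they transport a mass $m_t$ to a mass $m_{t-1}$.

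\textbf{The step $E_s$}, for $\sigma_s$ only. Normalize $V$ to vanish at $\pm1$, and replace it by $(DE_s\cdot V+\dot E_s)\circ E_s^{-1}$. The new Beltrami field $\mu'$ is the conformal image of $\mu$ on $E_s(U)$ and outside a fixed compact set. On that compact set,
$$|\mu'\circ E_s|\leq|\mu|+C\epsilon\,y^{10}(1+|V|+|\nabla V|),\qquad y=\Imag z .$$
Replace a tame mass $m$ by $m'=E_s^*m$. By Taylor's formula at the real axis, the hyperbolic norm of $DE_s$ is $1+O(\epsilon y^2)$, and the logarithm of its hyperbolic Jacobian has hyperbolic gradient $O(\epsilon y^2)$. So $m'$ is a mass if $\epsilon$ is small. On the compact set, $\rho_{m'}\leq Cy^{-6}\rho_{m'}(i)$. The bounds for $V$ stated after (\ref{cauchy}) now give
$$\int|\mu'|^2dm\leq\int|\mu|^2dm'+C\epsilon(1+\norm\mu^2)\rho_{m'}(i).$$

\textbf{The step $W$.} Differentiate the definition of $\Phi$. The new field is $G^t_*\mu$ on $G^t(\hp)$. On the gap it is $0$ for $\sigma_s$; for $\tau_s$ it is a field of modulus at most $(1-\norm\omega_\infty^2)^{-1}$, which we call the \textbf{source}. Any representative $\mu$ can be used, because the pullback by $G^t$ preserves integrable holomorphic quadratic differentials. Replace a tame mass $m$ by $(G^t)^*m$, which is tame by Lemma \ref{pick}. We say that the mass $g_t$ of the gap is \textbf{absorbed}.

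\textbf{The step $Q$.} Replace $\mu$ by $\mu^\sharp$, and $m$ by $m_\sharp-\beta m_r$, with $\beta$ as in Proposition \ref{fold}(3). We say that $\beta m_r$ is \textbf{deleted}. The deletion is \textbf{allowed} if
\begin{equation}\label{allowed}
\big(\Imag(\mu\,\overline w/w)\big)^2\geq|\mu|^2/2\quad\text{on the support of }\beta .
\end{equation}
In that case Proposition \ref{fold}(4) gives $\int|\mu^\sharp|^2dm\leq\int|\mu|^2d(m_\sharp-\beta m_r)$.

Start with any mass $m_T$, and suppose that all deletions are allowed. Write $\rho_t=\rho_{m_t}$ and $Z=\max_{t\leq T}\norm{\mu^t}$. Adding the estimates above, we obtain
\begin{align}
\int|\mu^T|^2dm_T&\leq C\epsilon(1+Z^2)\sum_{t=0}^T\rho_t(i)&&\text{for }\sigma_s,\label{esigma}\\
\int|\mu^T|^2dm_T&\leq\int|\mu^0|^2dm_0+C(\theta)\sum_{t=1}^Tg_t&&\text{for }\tau_s.\label{etau}
\end{align}
The last term is absent if we suppress the source.

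Take $\beta=0$, so that $m_0(\hp)+\sum g_t=m_T(\hp)$. Then (\ref{equiv}) and (\ref{etau}) show that the fields for $\tau_s$ are bounded independently of $t$ and $s$. Hence \emph{the maps $\tau_s^t(h^0_s)$ have $K(\theta)$-quasiconformal extensions}.

\section{Convergence of renormalization}\label{conv}

\subsection{Loss of mass}

Consider one of the orbits $h^t$, $0\leq t\leq T$, of the last section, and assume that all its terms have $K$-quasiconformal extensions. For $\sigma_s$ we assume $K\leq K_0$. Here $K_0>1$ is so close to $1$ that $\sum|L|^{1/K_0}$, taken over the intervals of level $k$, tends to $0$ exponentially. Such a $K_0$ exists by H\"older's inequality. In this subsection constants may depend on $K$. For $\sigma_s$ they do not depend on $\theta$.

We identify an interval with its image under $h^t$. Proposition \ref{real}(1) and (\ref{trap}) persist, by quasisymmetry.

Let $L$ be an interval of level $k$ at time $t$. Follow it forward until it is central or the time is $0$, and let $L_*$ be the interval reached. The \textbf{piece} over $L$ is the pullback of $D_{\pi/4}(L_*^-)\cap\hp$ by the inverse branches of (\ref{conj}), reflected into $\hp$ when necessary.

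By Lemma \ref{angle}, only the maps $E_s$ can increase the angle in this pullback. Since $|h^t(L)|\leq C|L|^{1/K}$, the total increase is less than $\pi/4$ for all $k$ at least some constant $k_1$. We only use these levels. So the piece lies in $U$ and in the half disc over $L$. The inverse branch is univalent on $D_{\pi/4}(L_*)$, and hence has bounded distortion on $D_{\pi/4}(L_*^-)$. As long as $L$ is not central, its piece lies in a side sector, and fields and masses on it are transported conformally.

Let $A_k^t$ be the union of the pieces of level $k$ at time $t$. For $t\geq1$, let $I^k$ be the central interval of level $k$ at that time, and put $a^t_k=\rho_t(i|I^k|)$.

\begin{lem}\label{exit}
The mass transported in one step from $A_k^t$ to the gap or to the complement of $A_k^{t-1}$ is at most $Ca_k^t$.
\end{lem}

\begin{proof}
Only the central piece matters. By (\ref{trap}) and bounded distortion, the image of the next piece under $G^tE_s$ contains all points of $\hp$ within $c|I^k|^\ell$ of $Q((I^k)^-)$. A point of the central piece of height at most $c'|I^k|$ is either very close to $0$, or lies in a side sector very close to the real axis. By Proposition \ref{fold}(2), it is sent into the next piece. The rest of the central piece is at bounded hyperbolic distance from $i|I^k|$.
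\end{proof}

Next we choose the deletions. We work in the target plane of $Q$, where the critical value is $0$. Let $L$ be the interval of level $k$ which contains it, and let $L'\subset L$ be an interval of level $k+1$ which does not. Let $p\in L'$ be the point which falls on a critical point when $L'$ first becomes central. Then $|p|\asymp|L'|\asymp|I^k|^\ell$. For a small constant $\delta$, let $B_k$ be the disc with center $p+\delta|L'|e^{i\pi/3}$ and radius $\delta^2|L'|$. It lies in the piece over $L'$, and these discs are disjoint.

To \emph{delete at level $k$} means to include in $\beta$ a bump of definite size supported on $B_k$. By Proposition \ref{fold}(2), the deleted mass $d^t_k$ satisfies
\begin{equation}\label{deleted}
d_k^t\geq c\,a_k^t .
\end{equation}

\begin{lem}\label{legal}
Deletion at level $k$ is allowed if the field has gone through more than $q_{k+1}$ previous passages. It is always allowed if the initial field is zero.
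\end{lem}

\begin{proof}
Follow $B_k$ until $L'$ is central. If $\delta$ is small, Koebe's theorem shows that it arrives in the sector $\pi/4\leq\arg z\leq3\pi/4$, by an almost affine map. By Proposition \ref{fold}(1), the field on $B_k$ is a real multiple of a number close to $e^{2\pi i/3}$. Since $\overline w/w$ is close to $1$ on $B_k$, we get (\ref{allowed}). If time $0$ is reached first and $\mu^0=0$, then the field vanishes on $B_k$.
\end{proof}

\begin{pro}\label{shield}
There is $\gamma>0$ such that, if we delete at all levels and all times, then
$$\sum_{t=1}^Tg_t+\sum_{t=0}^T\rho_t(i)\leq C\sum_{j\geq k_1}e^{-\gamma j}\,m_T(\hp\setminus A^T_j).$$
\end{pro}

\begin{proof}
Let $u_j^t=m_t(\hp\setminus A_j^t)$. The pieces of level $j$ over $L'$ have height exponentially small in $j-k$, relative to $|L'|$. So there is a constant $b$ such that $B_k$ meets no piece of level $j\geq k+b$. By Lemma \ref{exit},
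$$u_j^{t-1}+g_t+\sum_{k\leq j-b}d^t_k\leq u_j^t+Ca_j^t .$$
Multiply by $e^{-\gamma j}$ and sum over $j$. By (\ref{deleted}), the deletions contribute at least
$$\frac{c\,e^{-\gamma b}}{1-e^{-\gamma}}\sum_ke^{-\gamma k}a_k^t .$$
For small $\gamma$ the coefficient exceeds $C+1$. Therefore
$$\sum_je^{-\gamma j}u_j^{t-1}+e^{-\gamma k_1}(g_t+a^t_{k_1})\leq\sum_je^{-\gamma j}u_j^t .$$
Now sum over $t$. By the Harnack inequality, $\rho_t(i)\leq Ca^t_{k_1}$ for $t\geq1$, and $\rho_0(i)\leq Cu^0_{k_1}$.
\end{proof}

Fix an interval $L$ of level $k$, and three points $x_1<x_2<x_3$ of the critical orbits in $L$, with $x_3-x_1\asymp|L|$. Put
$$r(h)=\frac{h(x_2)-h(x_1)}{h(x_3)-h(x_1)}.$$
We consider times $T$ which correspond to the line of $L$. Take the affine coordinate in which $h^T(x_1)=0$ and $h^T(x_3)=1$, and let $m_T=|q_a|\,dA$ with $a=r(h^T)$. This mass has bounded total measure, and its measure outside the disc of radius $\varrho$ is $O(1/\varrho)$. By (\ref{cauchy}), the derivative of $r$ in the direction represented by $\mu$ satisfies
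\begin{equation}\label{test}
|Dr\cdot\mu|^2\leq C\int|\mu|^2dm_T .
\end{equation}
By (\ref{trap}), $m_T(\hp\setminus A_j^T)$ is exponentially small in $k-j$ for $j\leq k$. After decreasing $\gamma$, we get
\begin{equation}\label{tail}
\sum_je^{-\gamma j}m_T(\hp\setminus A_j^T)\leq Ce^{-\gamma k}.
\end{equation}

\begin{lem}[The initial path is forgotten]\label{memory}
For $\tau_s$, let $\mu^t$ be the fields obtained from $\mu^0$ with the source suppressed. Then $Dr\cdot\mu^T\to0$ as $T\to\infty$, uniformly in $s$.
\end{lem}

\begin{proof}
For $u\geq0$, let $M_u\subset P$ consist of the points $x_1,x_2,x_3$, the critical points, and their first $u$ iterates. Put $t=T-u$. By (\ref{escape}) and the construction of $W_{s\omega}$, the number $Dr\cdot\mu^T$ depends only on the restriction of the velocity $v$ at time $t$ to $M_u\cup(\re\setminus J)$. We construct a new field with the same restriction.

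Let $V$ solve $\db V=\mu^t$, with $v(\pm1)=0$. Recall that $\norm{\mu^t}\leq C$. By (\ref{escape}) and Proposition \ref{fold}(2), all the mass in a definite spherical neighborhood of $(\re\setminus J)\cup\{\infty\}$ is absorbed in the next step. Let $\chi_\infty$ be a cutoff function which equals $1$ near this set and is supported well inside that neighborhood.

Choose $j(u)\geq k_1$ so that each interval of level $j(u)$ contains at most one point of $M_u$. For each interval $Y$ of level between $k_1$ and $j(u)$ we make two choices.
\begin{itemize}
\item Let $l_Y$ be the affine function whose slope is the divided difference of $v$ across $Y$, and which agrees with $v$ at a point of $P\cap Y$. We take this point in $M_u$ when possible.
\item Let $\chi_Y$ be a symmetric cutoff function, equal to $1$ on $P\cap Y$ and supported in the disc over $Y$, with $|\db\chi_Y|\leq Cy^{10}/|Y|^{11}$.
\end{itemize}
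Let $Y^+$ be the interval of the previous level which contains $Y$, and put $l_{Y^+}=0$ if $Y$ has level $k_1$. Since $v$ has bounded Zygmund norm, $l_Y-l_{Y^+}=O(|Y|)$ on the disc over $Y$. The field
$$\hat V=\chi_\infty V+\sum_Y\chi_Y\,(l_Y-l_{Y^+})$$
agrees with $v$ on $M_u\cup(\re\setminus J)$. At any point, the nonzero terms $\db\chi_Y\cdot(l_Y-l_{Y^+})$ are dominated by the numbers $C(y/|Y|)^{10}$, which decay geometrically. So the Harnack inequality gives
\begin{equation}\label{whitney}
\int|\db\hat V|^2dm_t\leq C\Big(g_t+\sum_Y\rho_t(z_Y)\Big),
\end{equation}
where $z_Y$ is a point well inside the piece over $Y$, at height comparable to $|Y|$. The constant does not depend on $u$.

The mass near $z_Y$ reaches a central piece, with bounded distortion, in fewer than $q_{j(u)}$ steps. Different intervals of the same level arrive at different times. Suppose that we delete at the levels up to $j(u)$ during these $q_{j(u)}$ steps. Then, by (\ref{deleted}), the right side of (\ref{whitney}) is at most a constant times the mass deleted or absorbed in this window of time.

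Now put $u_1=0$ and $u_{p+1}=u_p+3q_{j(u_p)+1}$. Transport $m_T$, deleting as above in the windows which begin at $u_1,u_2,\dots$, and at no other times. Fix $p$, and restart the fields at time $T-u_p$ from $\db\hat V$. This does not change $Dr\cdot\mu^T$. By Lemma \ref{legal}, the deletions in the earlier windows are allowed. By (\ref{test}), (\ref{etau}) and (\ref{whitney}), $|Dr\cdot\mu^T|^2$ is at most $C$ times the mass lost in the $p$-th window.

The windows are disjoint and do not depend on $s$, and the total mass is bounded. Hence $|Dr\cdot\mu^T|^2\leq C/p$ whenever $T\geq u_{p+1}$.
\end{proof}

\subsection{Exponential convergence}

\begin{thm}[Exponential convergence]\label{main}
Let $n\geq1$, $N\geq2$, and let $\ell_1,\dots,\ell_n\geq10^4$ be real numbers. There are $\alpha<1$ and $\delta,\beta>0$ with the following property. Let $f$ and $\tilde f$ be infinitely renormalizable maps of type $n$ with these exponents and with the same combinatorics, bounded by $N$. Let $\phi_i^k$ and $\tilde\phi_i^k$ be the diffeomorphisms in the factors of $R^kf$ and $R^k\tilde f$. Then, for all large $k$,
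$$|\phi_i^k(z)-\tilde\phi_i^k(z)|\leq\alpha^k\qquad\text{whenever }\dist(z,[-1,0])\leq\delta,$$
and $|R^kf-R^k\tilde f|\leq\alpha^k$ on $I$. Furthermore, the conjugacy between the postcritical sets extends to a $C^{1+\beta}$ diffeomorphism.
\end{thm}

\begin{proof}
\textbf{Choice of $\theta$.} Fix $T$. Suppose that the maps $\sigma_s^t(\id)$, $t\leq T$, have $K_0$-quasiconformal extensions. By Lemma \ref{legal} all deletions are allowed. So (\ref{equiv}), (\ref{esigma}) and Proposition \ref{shield} give $Z^2\leq C\epsilon(1+Z^2)$, with $C$ independent of $\theta$ and $T$. Thus $Z\leq C\sqrt\epsilon$ for small $\epsilon$.

The hypothesis holds at $s=0$, where all these maps are the identity. As long as it holds, the dilatations are at most $e^{C\sqrt\epsilon}$. Fix $\theta$ so that this number is less than $K_0$. By continuity in $s$, the hypothesis then holds for all $s\in[0,1]$. Now $K(\theta)$ is also a constant.

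\textbf{Ratios.} Take $r$ as above, at level $k$. Put $h=\sigma_1^T(\id)$ and $\tilde h=\tilde\sigma_1^T(\id)$. Combine (\ref{test}), (\ref{esigma}), Proposition \ref{shield} and (\ref{tail}), and integrate in $s$. Doing this for $f$ and for $\tilde f$, we obtain
$$|r(\id)-r(h)|\leq Ce^{-\gamma k/2},\qquad |r(\eta)-r(\tilde h\circ\eta)|\leq Ce^{-\gamma k/2}.$$
For $\tau_s$, split $\mu^T$ into the part due to $\mu^0$ and the part due to the source. Lemma \ref{memory} applies to the first part. The second has zero initial field, so it is estimated as before, with (\ref{etau}) in place of (\ref{esigma}). By Lemma \ref{ends},
$$|r(h)-r(\tilde h\circ\eta)|\leq Ce^{-\gamma k/2}+o(1)\qquad\text{as }T\to\infty .$$
Therefore
\begin{equation}\label{ratio}
|r(\eta)-r(\id)|\leq Ce^{-\gamma k/2}.
\end{equation}
By density, this holds with $x_1,x_3$ the extreme points of $P\cap L$, and $x_2$ any point of $P\cap L$.

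\textbf{Rigidity.} By (\ref{ratio}), the slopes of $\eta$ across $P\cap L$, for two nested intervals of levels $k$ and $k+1$, have ratio $1+O(e^{-\gamma k/2})$. So they converge to a positive function $\eta'$ on $P$. Two points of $P$ which are first separated at level $k+1$ are at distance comparable to $|L|\geq c^k$. Hence, for some $\beta>0$, the function $\eta'$ is $\beta$-H\"older and
$$|\eta(y)-\eta(x)-\eta'(x)(y-x)|\leq C|y-x|^{1+\beta}\qquad(x,y\in P).$$
Whitney's theorem gives the extension. The same holds before the preliminary renormalization, since the original postcritical set is a finite union of diffeomorphic copies of the new one.

\textbf{The maps.} Rescale the central intervals of level $k$ of both maps to $I$, and label the exponents as in $R^kf$. By (\ref{ratio}), the conjugacy on the $i$-th line is exponentially close on $P$ to a linear map $x\mapsto\lambda_ix$, with $\lambda_i\asymp1$. So the function
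$$\lambda_{i+1}\phi_i^k(z)-\tilde\phi^k_i(\lambda_i^{\ell_i}z)$$
is exponentially small on $Q_i(P)$. It is holomorphic and bounded on a definite neighborhood of $[-\min(1,\lambda_i^{-\ell_i}),0]$. The set $Q_i(P)$ has definite logarithmic capacity, by bounded geometry. By the two constants theorem, the function is exponentially small on a smaller definite neighborhood of that interval.

We claim that $\lambda_i\to1$. Otherwise pass to a limit. Exchanging $f$ and $\tilde f$ if necessary, we have $\lambda_i>1$ for one $i$, and then for all $i$. The limit of $R^kf$ is increasing on $[-1,-1/\lambda_1]$ and fixes both endpoints. So it has a fixed point which is not repelling, contrary to Proposition \ref{real}(3).

Finally, the fixed point $-1$ is uniformly repelling. So an exponentially small perturbation moves it by an exponentially small amount. Thus $\lambda_i-1$ is exponentially small, and the theorem follows.
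\end{proof}

\section{Small exponents}\label{small}

Renormalization can be unstable for Lorenz maps \cite{MW}. Here we show that it can also fail to converge for multimodal maps with symmetric critical points. As in \cite{Ma}, the periodic points come from a topological fixed point theorem.

\begin{thm}[Failure of universality]\label{counter}
There are $n$ and $\epsilon>0$ with the following property. If $\ell_1=4$ and $1<\ell_i<1+\epsilon$ for $2\leq i\leq n$, then there are two different maps $f,\tilde f$ of type $n$, with these exponents and the same combinatorics, such that $R^df=f$ and $R^d\tilde f=\tilde f$ for some $d\geq1$.
\end{thm}

\begin{proof}
Write
$$f_i(x)=-1+(1+v_i)\,\psi_i(1-|x|^{\ell_i}),$$
where $v_i$ is the critical value and $\psi_i$ is an increasing diffeomorphism of $[0,1]$.

\textbf{A pullback map with two trapping regions.} First let $\psi_i=\id$, and let $\ell_i=1$ for $i\geq2$. Divide the range of $f_1$ into four consecutive intervals, of relative lengths $W,X,Y,Z$. Their pullbacks divide $[-1,0]$ into intervals $w,x,y,z$, whose lengths satisfy
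$$z=Z^{1/4},\qquad y+z=(Y+Z)^{1/4},\qquad x+y+z=(X+Y+Z)^{1/4}.$$
We record this partition by the word $wxyz$, and we extend it to $[0,1]$ by symmetry.

Choose the critical value $v_n$ to be a partition point in $(0,1)$. The word of the range of $f_n$ is then the previous word followed by the reverse of one of its suffixes. We call this \emph{reflecting} the suffix. Pull back by $f_n$, which preserves relative lengths, and choose $v_{n-1},\dots,v_1$ in the same way. Let $K=2^m$ and $n=2m+3$, and make the following choices:
\begin{itemize}
\item reflect $xyz$;
\item reflect the final block of letters $x$, $m$ times;
\item reflect $x\,yzzy\,x^K$, and then reflect $yx$;
\item reflect the final block of letters $y$, $m-1$ times;
\item reflect $x^{2K}\,yzzyxx\,y^{K/2}$.
\end{itemize}
The new word of the range of $f_1$ is
\begin{equation}\label{word}
wx\ \big|\ yzzy\,x^{2K}\ \big|\ yzzyxx\,y^K\,xxyzzy\ \big|\ x^{2K}.
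\end{equation}
The bars define four new intervals. We obtain a continuous map $\Theta$ of the simplex of relative lengths, with
$$\Theta(W,X,Y,Z)=\frac{(0,\,2x,\,y,\,2x)}{4x+y}+O\Big(\frac1{K(x+y)}\Big).$$

For small $\epsilon_1$, consider the convex regions
$$\mathcal K_1=\{W,\,Y,\,|X-Z|\leq\epsilon_1\},\qquad\mathcal K_2=\{W,\,X,\,Z\leq\epsilon_1\}.$$
On both of them $x+y$ is bounded below. As $\epsilon_1\to0$,
$$\frac y{4x}=\frac{(1+o(1))\,Y}{8(2^{1/4}-1)}\leq0.7\,Y\ \text{ on }\mathcal K_1,\qquad\frac{2x}y=\frac{(1+o(1))\,X}2\leq0.7\,X\ \text{ on }\mathcal K_2 .$$
Fix $\epsilon_1$, and add to both regions the conditions $X,Y\geq K^{-2}$ and $W,Z\geq K^{-4}$. By (\ref{word}), the new $X,Y$ are at least $c/K$, and the new $W,Z$ are at least $cX/K$. So for large $K$, the map $\Theta$ sends each $\mathcal K_j$ into its interior.

This property persists under three small perturbations. We may change $\ell_2,\dots,\ell_n$; we may change the $\psi_i$; and we may take $v_i=p_i+e_i$, where $p_i$ is the prescribed partition point and $e_i$ is small. Fix the exponents, larger than $1$. A fixed point of the perturbed map $\Theta_{e,\psi}$ defines a map $f$ of type $n$. The maps obtained from $\mathcal K_1$ and $\mathcal K_2$ are different, because $v_{n-1}\asymp x$ is small only in the second case.

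\textbf{Critically finite maps.} Suppose that $e=0$ and $\psi=\id$, and consider a fixed point in $\mathcal K_1\cup\mathcal K_2$. The critical points lie between equal letters, while every reflected suffix begins between different letters. So each critical value is mapped to a bar of (\ref{word}) without meeting a critical point. Every bar lies between an $x$ and a $y$, so $F^n$ maps it to the middle bar $a$. Thus all critical orbits land on the fixed point $a$ of $F^n$.

The Schwarzian derivative is negative and $-1$ is repelling, so all periodic points are repelling by Singer's theorem \cite{MS}. The first letter of $Y$ is mapped increasingly onto $Y$. Hence every point of $Y$ has a backward orbit which converges to $a$. Moreover $F^n(Y)\supset X\cup Y\cup Z$, and the forward images of this interval contain all critical points. So each critical point has a backward orbit which converges to $a$. It meets no other critical point.

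Start at the critical point of the line $i+1$, and follow this backward orbit for $M$ turns near $a$. Then go backwards along the orbit of $p_i$. We get an inverse branch $g_i$ of an iterate of $F$. It is univalent on a fixed disc about $0$, and its image shrinks to $p_i$ as $M\to\infty$. The intermediate images of the disc stay a fixed distance away from the critical points.

These branches are specified by the words, and the set of fixed points is compact. So these statements hold uniformly for all fixed points of $\Theta_{e,\psi}$, provided that $e$ and $\psi-\id$ are small.

\textbf{Fixed points of renormalization.} Given small numbers $r_i>0$, put $\hat g_i(x)=g_i(\pm r_{i+1}x)$, with the sign that makes $\hat g_i$ increasing. We want to solve
\begin{equation}\label{fixed}
f_i(r_ix)=\hat g_i(f_i(x)),\qquad x\in I .
\end{equation}
Write $[\cdot]$ for the affine rescaling of an increasing diffeomorphism to one of $[0,1]$. Define $e',r',\psi'$ by
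\begin{gather*}
e_i'=\hat g_i(v_i)-p_i,\qquad f_i(0)-f_i(r_i')=\hat g_i(v_i)-\hat g_i(-1),\\
\psi_i'=\big[\hat g_i|_{[-1,v_i]}\big]^{-1}\circ\big[\psi_i|_{[1-r_i^{\ell_i},1]}\big].
\end{gather*}
Then (\ref{fixed}) is equivalent to $(e',r',\psi')=(e,r,\psi)$.

Let $\mathcal B$ be the set of $(e,r,\psi)$ such that $|e_i|\leq\delta$ and $r_-\leq r_i\leq r_+$, and such that $\psi_i$ fixes $0$ and $1$, is real and holomorphic on the open $1$-neighborhood of $[0,1]$, and satisfies $|\psi_i-\id|\leq\delta$ there. This set is convex, and compact for locally uniform convergence. Choose the constants in the following order:
\begin{itemize}
\item $\delta$ so small that the previous step applies;
\item $r_+$ so small that $|\psi_i'-\id|\leq\delta$ for all $M$, which is possible by Koebe's theorem;
\item $M$ so large that $|e_i'|\leq\delta$ and $r_i'\leq r_+$;
\item $r_-$ so small that $r_i'\geq(c(M)\,r_-)^{1/\ell_i}\geq r_-$. Here we use $\ell_i>1$.
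\end{itemize}
Thus $(e',r',\psi')$ is a continuous map into $\mathcal B$. It is defined on the closed subset of $\mathcal K_j\times\mathcal B$ where the first coordinate is fixed by $\Theta_{e,\psi}$. By Dugundji's theorem it extends to $\mathcal K_j\times\mathcal B$, with values in $\mathcal B$. Together with $\Theta_{e,\psi}$ it gives a self-map of $\mathcal K_j\times\mathcal B$, which has a fixed point by the Schauder--Tychonoff theorem. This point lies in the closed subset, so it solves (\ref{fixed}).

The intervals $[-r_i,r_i]$ and their pullbacks along the branches $g_i$ form a cycle. They are disjoint. Indeed, if two of them met, we could iterate until one is central; then the other would be central too, and they would coincide. So $R^df=f$ for some $d$.

Finally, the itineraries of the critical points are the same for $j=1,2$. Between visits to the central intervals they are prescribed by the branches $g_i$. At those visits they are determined inductively by (\ref{fixed}).
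\end{proof}

\section{Appendix}

\subsection{Real bounds}

We recall the smallest interval argument, to make clear that it does not need integer exponents. We use the real Koebe principle and the absence of wandering intervals \cite[Chapter IV]{MS}. The latter implies that $P$ is a minimal Cantor set and that all the intervals below shrink as $k\to\infty$. So the Koebe constants are eventually independent of $f$.

\begin{proof}[Proof of Proposition \ref{real}]
For each interval $L$ of level $k$, consider the convex hull of $P\cap L$. The map $F$ sends hulls onto hulls. If $\Delta$ is the shortest hull of level $k$, the open interval $3\Delta$ contains no other hull. So neither do its pullbacks along the cycle. They have bounded intersection multiplicity, and boundedly many of them contain a critical point. By the Koebe principle and the power law, every hull $\Delta$ has a definite neighborhood which contains no other hull. Pulling back these neighborhoods in the same way, we get
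\begin{equation}\label{lip}
|DF^j|\leq C\,|F^j(\Delta)|/|\Delta|\quad\text{on a definite neighborhood of }\Delta,\quad j\leq N^2q_k .
\end{equation}

Let $\Delta'\subset\Delta$ be central hulls of levels $k+1$ and $k$. The map $F^{q_{k+1}}$ sends $\Delta'$ onto itself, with derivative at most $C(|\Delta'|/|\Delta|)^{\ell-1}$. So $|\Delta'|\asymp|\Delta|$. By (\ref{lip}), the same holds for all nested hulls of consecutive levels.

If $x\in P\cap\Delta$, the points $F^{jq_k}(x)$, $j\leq N^2$, visit at least four hulls of level $k+2$. So they spread over a definite part of $\Delta$. By (\ref{lip}), $x$ cannot be very close to a fixed point of $F^{q_k}$. Nor can it be very close to another hull, since these iterates would then all stay near one end of $\Delta$.

A central interval of level $k$ lies in the symmetrization of the central hull of level $k-1$. So it is comparable to its own hull, and the periodic orbit of its boundary lies in hulls of level $k-1$. By the last paragraph, its endpoints are at a definite relative distance from $P$. All critical values of iterates lie in $P$, so we obtain the extension in (2). Its pullbacks have bounded multiplicity. By the Koebe principle, $P\cap L$ is well inside $L$ and has comparable diameter, for every $L$.

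If $L'\subset L$ have consecutive levels, then $F^{q_{k+1}}$ has bounded derivative on $L$. It maps $\partial L$ into $\partial L$, and $\partial L'$ into the hull of $P\cap L$. This proves (1), and (1) gives the statement on lengths in (2).

Lemma \ref{angle} now gives the holomorphic extensions in (3). It also shows that, for any limit, the maps $\phi_i^{-1}$ extend to univalent self-maps of $\hp$. So a limit has negative Schwarzian derivative, and it is infinitely renormalizable by (1). By Singer's theorem, a non-repelling cycle in the interior of $I$ would attract a critical point, which is impossible. The fixed point $-1$ is an interior periodic point for a limit of the preceding renormalizations, so it is repelling too.
\end{proof}

\end{document}
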